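# The Optimal Tightness Exponent in Robust Quadratic Optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study robust convex quadratic and conic quadratic constraints that are convex in the uncertain parameters, for an arbitrary semidefinite representable uncertainty set. Let the constraint have $m$ rows and let the set be described by a linear matrix inequality of order $N$. We prove that, for every $\varepsilon>0$, a fixed level of the matrix sum-of-squares hierarchy gives inner and outer approximations that are tight within a factor $O_\varepsilon(m^{1/4}N^\varepsilon)$. The guarantee holds whenever the set is symmetric or the right-hand side is certain. Methods that only evaluate the support function of the set cannot do better than about $m^{1/2}$. We also prove that no semidefinite formulation of polynomial size has an exponent below $1/4$, already for the nuclear norm ball. As an application we obtain a guarantee for robust norm approximation.

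## 1 Introduction

The data of a quadratic optimization problem are rarely exact. Robust Optimization asks that each constraint hold for all data in a compact convex uncertainty set $\mathcal Z$. Two basic cases are

$$
\|A(\Delta)y\|^2+b(\Delta)^Ty+c\le0\quad\text{and}\quad\|A(\Delta)y\|+b(\Delta)^Ty+c\le0,\qquad\forall\Delta\in\mathcal Z,\tag{1}
$$

where $y\in\mathbb R^n$ is the decision and $A(\cdot)$, $b(\cdot)$ are affine. Both have the form

$$
\|u(\Delta,y)\|\le\tau(\Delta,y),\qquad\forall\Delta\in\mathcal Z,\tag{2}
$$

with $u\in\mathbb R^m$ and $\tau\in\mathbb R$ affine in each argument. For the first constraint in (1), take $u=(2Ay,\,1+b^Ty+c)$ and $\tau=1-b^Ty-c$. We write $\mathcal Y(\mathcal Z)$ for the set of $y$ satisfying (2).

Checking (2) is NP-hard in general, so one replaces it by a tractable inner approximation $\mathcal Y'\subseteq\mathcal Y(\mathcal Z)$. For $\mathcal Z=-\mathcal Z$, the approximation is *tight within $\vartheta$* if it contains $\mathcal Y(\vartheta\mathcal Z)$; see [3].

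Marandi, Ben-Tal, den Hertog and Melenberg [15] treat a wide class of uncertainty sets, built from matrix norms and the semidefinite cone by intersections, sums and similar rules. They reformulate exactly the constraints that are concave in $\Delta$. For (1) they give inner and outer approximations and an additive violation bound, but no tightness factor. This leaves the question of how well (1) can be approximated over such general sets.

Good factors are known under structural assumptions. Ben-Tal, Nemirovski and Roos [4] obtain a logarithmic factor for intersections of concentric ellipsoids. Juditsky, Kotsalis and Nemirovski [11] treat ellitopes and spectratopes, and Bhattiprolu, Lee and Naor [5] treat many bodies of bounded type 2 constant. These classes do not cover general polyhedral lifts or the nuclear norm ball.

For a general set, bounding each row of $u$ through the support function loses a factor $\sqrt m$. Brieden et al. [6] show that polynomially many oracle calls cannot estimate the Euclidean radius of a body in $\mathbb R^m$ within less than order $\sqrt{m/\log m}$. For the nuclear norm ball the problem contains the spectral norm of a 3-tensor, where $\sqrt{m/\log m}$ is also, to our knowledge, the best published factor [17]. Hopkins and Tiegel [10] recently obtained polynomial improvements for the related $2\to q$ norms. The hierarchy of Scherer and Hol [16], applied to radii of spectrahedra in [12], converges asymptotically. We know of no earlier bound that beats the exponent $1/2$ at a fixed level for general sets.

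This paper makes three contributions.

First, we prove that a fixed level of this hierarchy bounds the Euclidean radius of *every* $r$-dimensional semidefinite representable set within $O_\varepsilon(r^{1/4}N^\varepsilon)$ (Theorem 1). The main new tool is an inequality that controls higher moment tensors by reweighted second moments (Proposition 1).

Second, we deduce inner and outer approximations of (2) that are tight within $O_\varepsilon(m^{1/4}N^\varepsilon)$ (Theorem 2).

Third, we show unconditionally that the exponent $1/4$ is optimal among all semidefinite formulations of polynomial size (Theorem 3). This complements lower bounds for sum-of-squares on random tensors [9] and for general semidefinite formulations [7, 13, 14].

Two recent techniques enter the proofs. Lemma 3 adapts the reflection argument of Guo, Yao and Zhou [8], who also credit concurrent work of Nilsson. Proposition 2 uses the decomposition of smoothed matrix functions due to Kothari and Lin [13]; see also [18]. We prove both in the form needed here. We also use the ideas of reweighting [2] and pseudo-calibration [1].

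Section 2 fixes notation. Section 3 proves the radius bound, Section 4 derives the approximations, and Section 5 proves their optimality. Section 6 gives an application. The appendix contains the proofs of the lemmas and propositions.

## 2 Preliminaries

We write $\|\cdot\|$ for the Euclidean norm of a vector or tensor, so for matrices it is the Frobenius norm. The spectral norm is $\|\cdot\|_{\rm op}$ and the nuclear norm is $\|\cdot\|_\Sigma$. The letter $g$ denotes a standard Gaussian vector. Constants $C$ depend only on $\varepsilon$, unless stated otherwise, and may change from line to line.

**Definition 1.** A *standard representation of order $N$* of a set $\mathcal Z$ consists of an affine symmetric $N\times N$ matrix $S(\xi)$, $\xi\in\mathbb R^p$, and an affine map $\Delta(\cdot)$ such that:

- $\mathcal S=\{\xi:S(\xi)\succeq0\}$ is bounded and contains a point with $S(\xi)\succ0$;
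- $\mathcal Z=\Delta(\mathcal S)$.

The next lemma shows that the first requirement costs nothing.

**Lemma 1.** *If a nonempty bounded set is an affine image of the solution set of a linear matrix inequality of order $N$, then its closure has a standard representation of order $N$.*

*Proof.* Appendix A.1. ∎

We take $N\ge2$. Translate the maximizer of $\log\det S$ to the origin and apply a congruence. We may then assume

$$
S(0)=I,\qquad \operatorname{tr}S(\xi)=N\quad\text{for all }\xi.\tag{3}
$$

Boundedness gives $p+1\le N^2$. The following cones do not depend on the normalization (3).

**Definition 2.** Let $\mathcal M^d_\ell$ be the cone of finite sums $\sum_iP_i(\xi)^TS(\xi)P_i(\xi)$, where the $P_i$ are $N\times d$ polynomial matrices of degree at most $\ell$. Put $\mathcal M_\ell=\mathcal M^1_\ell$. Let $\mathcal L_\ell$ be the cone of linear functionals on $\mathbb R[\xi]$ that are nonnegative on $\mathcal M_\ell$.

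Elements of $\mathcal M_\ell^d$ are positive semidefinite on $\mathcal S$. Membership in $\mathcal M^d_\ell$ is a semidefinite constraint with a Gram matrix of order at most $dN^{2\ell+1}$.

**Lemma 2.**

*(i) Every affine function that is nonnegative on $\mathcal S$ equals $\operatorname{tr}(FS(\xi))$ for some $F\succeq0$, and so lies in $\mathcal M_0$.*

*(ii) If $f\in\mathcal M_\ell$ and $P$ is a polynomial matrix with $d$ columns and degree at most $k$, then $fP^TP\in\mathcal M^d_{\ell+k}$.*

*(iii) If $a$ is affine and $|a|\le R$ on $\mathcal S$, then $R^2-a^2\in\mathcal M_1$.*

*(iv) The cone $\mathcal M_\ell$ is closed.*

*(v) Let $\ell\ge1$, let $\alpha,\beta\ge0$ be constants, and let $w(\xi)\in\mathbb R^d$ be affine. If $\alpha\beta-\|w\|^2\in\mathcal M_\ell$, then $\begin{bmatrix}\alpha&w^T\\w&\beta I\end{bmatrix}\in\mathcal M_\ell^{d+1}$.*

*Proof.* Appendix A.2. ∎

By (i) and (ii), every $L\in\mathcal L_\ell$ is nonnegative on squares of polynomials of degree at most $\ell$. It therefore satisfies the Cauchy–Schwarz inequality in that degree.

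## 3 The radius of a semidefinite representable set

Given a functional $L$ and a vector $w\in\mathbb R^r$ of variables or affine functions, define the moment matrices

$$
\Omega_k=L\big(w^{\otimes k}(w^{\otimes k})^T\big).
$$

The main theorem of this section says that, in Frobenius norm, $\Omega_1$ is almost as small as it would be for a probability distribution on $w(\mathcal S)$.

**Theorem 1.** *For every $\varepsilon>0$ there are $\ell=\ell_\varepsilon\ge1$ and $C_\varepsilon\ge1$ with the following property. Let $S$ belong to a standard representation of order $N$. Let $w(\xi)$ be an affine map whose values span a space of dimension at most $r$, and put $R=\max_{\mathcal S}\|w\|$. Then:*

*(I) $\|L(ww^T)\|\le C_\varepsilon N^\varepsilon R^2L(1)$ for every $L\in\mathcal L_\ell$;*

*(II) $\kappa^2R^2-\|w\|^2\in\mathcal M_\ell$, where $\kappa=C_\varepsilon N^\varepsilon r^{1/4}$.*

The proof combines two propositions. The first does not involve $S$.

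**Proposition 1.** *For every $\varepsilon>0$ and $k_0\ge1$ there are $K_*\ge k_0$ and $C$, depending only on $\varepsilon$ and $k_0$, such that the following holds. Let $L$ be a linear functional on polynomials in $w\in\mathbb R^r$, with $L(1)=1$ and $L(f^2)\ge0$ for $\deg f\le K_*$. Suppose that $W\ge0$ and*

$$
L\Big(\prod_{i=1}^kw^TX_iw\Big)\le W^k\prod_{i=1}^k\|X_i\|\qquad\text{for all }k\le K_*\text{ and }X_i\succeq0.\tag{4}
$$

*Then $\|\Omega_k\|\le(Cr^\varepsilon W)^k$ for all $k\le k_0$.*

*Proof.* Appendix A.4. ∎

The bound obtained from traces is only $\|\Omega_k\|\le(\sqrt r\,W)^k$. Proposition 1 removes almost all of the factor $\sqrt r$.

The second proposition shows that small moment tensors force $w(\mathcal S)$ to be wide in Gaussian directions.

**Proposition 2.** *Let $0<\varepsilon\le1$ and $j=\lceil4/\varepsilon\rceil$. Let $L\in\mathcal L_{2j}$ with $L(1)=1$, and let $w(\xi)\in\mathbb R^r$ be affine. Suppose that $Q>0$ and $\|\Omega_k\|\le Q^k$ for all $k\le2j$. Let $x:\mathbb R^r\to\mathbb R^r$ be bounded, odd and Borel, with $\langle x(z),w(\xi)\rangle\le1$ for all $z$ and all $\xi\in\mathcal S$. Put $\chi^2=\mathbb E\|x(g)\|^2$. Then*

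$$
\mathbb E\langle x(g),\Omega_1g\rangle\le C\big(N^\varepsilon\sqrt Q+N^{-2\varepsilon}\chi Q\big).
$$

*Proof.* Appendix A.5. ∎

*Proof of Theorem 1.* We may assume $\varepsilon\le1$ and $R>0$. In orthonormal coordinates on the span of $w$, we may also assume $w\in\mathbb R^r$ and $r\le p+1\le N^2$.

(I) Let $W_\ell$ be the least number such that $\|L(ww^T)\|\le W_\ell L(1)$ for all $L\in\mathcal L_\ell$. Lemma 2(iii), applied to each coordinate, gives $W_\ell\le rR^2\le N^2R^2$ for $\ell\ge1$. Point evaluations give $W_\ell>0$.

Take $K_*$ from Proposition 1 with parameters $\varepsilon/2$ and $k_0=2j$. Let $L\in\mathcal L_{\ell+K_*}$ with $L(1)=1$. For $k\le K_*$ and $X_i\succeq0$, the polynomial $f=\prod_{i<k}w^TX_iw$ is a sum of squares of polynomials of degree at most $K_*$. Hence $L(f\,\cdot)\in\mathcal L_\ell$, and

$$
L(f\,w^TX_kw)\le W_\ell\|X_k\|\,L(f).
$$

By induction on $k$, (4) holds with $W=W_\ell$. So the moment hypothesis of Proposition 2 holds with $Q=CN^\varepsilon W_\ell$.

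Apply Proposition 2 to $x(z)=\Omega_1z/(R\|\Omega_1z\|)$, with $x(z)=0$ when $\Omega_1z=0$. Here $\chi\le1/R$, and $\mathbb E\|\Omega_1g\|\ge\sqrt{2/\pi}\,\|\Omega_1\|$. Therefore

$$
\|\Omega_1\|\le C\big(N^\varepsilon R\sqrt Q+N^{-2\varepsilon}Q\big)\le C\big(N^{4\varepsilon}R^2+N^{-2\varepsilon}Q\big),
$$

where the second step is the arithmetic–geometric mean inequality. Functionals with $L(1)=0$ have $\Omega_1=0$, so we have proved

$$
W_{\ell+K_*}\le C\big(N^{4\varepsilon}R^2+N^{-\varepsilon}W_\ell\big).
$$

Start from $W_1\le N^2R^2$ and iterate $\lceil2/\varepsilon\rceil$ times. This gives $W_\ell\le CN^{4\varepsilon}R^2$ at a level that depends only on $\varepsilon$. Replacing $\varepsilon$ by $\varepsilon/4$ proves (I).

(II) For $L\in\mathcal L_\ell$, part (I) gives

$$
L(\|w\|^2)=\operatorname{tr}\Omega_1\le\sqrt r\,\|\Omega_1\|\le\kappa^2R^2L(1).
$$

Since $\mathcal M_\ell$ is closed, the separation theorem gives (II). ∎

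**Remark 1.** The level $\ell_\varepsilon$ produced by the proof grows at least like a tower of exponentials in $1/\varepsilon$. The theorem determines the exponent attainable at polynomial size, but does not suggest a practical level. It also does not construct a point of large norm.

## 4 Tractable inner and outer approximations of constraints that are convex in the uncertain parameters

Let $\mathcal Z$ have a standard representation of order $N$. Define

$$
\mathcal Y_\ell(\mathcal Z)=\left\{y:\ \begin{bmatrix}\tau(\Delta(\xi),y)&u(\Delta(\xi),y)^T\\u(\Delta(\xi),y)&\tau(\Delta(\xi),y)I_m\end{bmatrix}\in\mathcal M_\ell^{m+1}\right\}.\tag{5}
$$

The matrix is affine in $y$. For fixed $\ell$, (5) is therefore an explicit semidefinite system of size polynomial in $m$, $n$ and $N$.

**Theorem 2.** *Let $\varepsilon>0$. Take $\ell$ and $\kappa=C_\varepsilon N^\varepsilon r^{1/4}$ from Theorem 1, with $r=\min\{m,1+\dim\mathcal Z\}$. Then:*

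*(I) For every $\mathcal Z$,*

$$
\mathcal Y(2\kappa\mathcal Z)\cap\mathcal Y(-2\kappa\mathcal Z)\subseteq\mathcal Y_\ell(\mathcal Z)\subseteq\mathcal Y(\mathcal Z).
$$

*(II) If $\mathcal Z=-\mathcal Z$, then $\mathcal Y_\ell(\mathcal Z)$ is an inner approximation of (2) that is tight within $2\kappa$, and $\mathcal Y_\ell(\mathcal Z/(2\kappa))$ is an outer approximation.*

*(III) If $\tau$ does not depend on $\Delta$, then for every $\mathcal Z$, symmetric or not, system (5) with $\tau$ replaced by $\kappa\tau$ is an outer approximation of (2).*

*Proof.* (I) The matrix in (5) is positive semidefinite exactly when $\|u\|\le\tau$. This gives the second inclusion.

For the first inclusion, fix $y$ that is feasible for both $2\kappa\mathcal Z$ and $-2\kappa\mathcal Z$. Rotate $\mathbb R^m$ so that $u(0,y)$ is a multiple of the first unit vector. Write $u=(u_1,w)$, so that $w$ is linear in $\Delta$. Put

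$$
\alpha=\tau+u_1=\alpha_0+\alpha_1(\Delta),\qquad\beta=\tau-u_1=\beta_0+\beta_1(\Delta),
$$

with $\alpha_1,\beta_1$ linear. The inequality $\|u\|\le\tau$ says that $\alpha,\beta\ge0$ and $\|w\|^2\le\alpha\beta$.

Apply this at $2\kappa\Delta$ and at $-2\kappa\Delta$, and multiply the two bounds on $\|w\|^2$. For $\Delta\in\mathcal Z$ we obtain

$$
2\kappa|\alpha_1|\le\alpha_0,\qquad2\kappa|\beta_1|\le\beta_0,\qquad4\kappa^2\|w\|^2\le\alpha_0\beta_0.
$$

By Theorem 1(II), $\alpha_0\beta_0/4-\|w\|^2\in\mathcal M_\ell$. Also $\alpha-\alpha_0/2$ and $\beta-\beta_0/2$ lie in $\mathcal M_0$, because $\kappa\ge1$. Lemma 2(ii) and (v) now show that

$$
\begin{bmatrix}\alpha&w^T\\w&\beta I\end{bmatrix},\ \begin{bmatrix}\beta&w^T\\w&\alpha I\end{bmatrix}\in\mathcal M_\ell^m.\tag{6}
$$

After a rotation of its first two coordinates, the matrix in (5) becomes

$$
\begin{bmatrix}\alpha&0&w^T/\sqrt2\\0&0&0\\w/\sqrt2&0&\beta I/2\end{bmatrix}+\begin{bmatrix}0&0&0\\0&\beta&w^T/\sqrt2\\0&w/\sqrt2&\alpha I/2\end{bmatrix}.
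$$

Each summand is $B^TEB$ for a constant matrix $B$ and one of the matrices $E$ in (6). Hence $y\in\mathcal Y_\ell(\mathcal Z)$.

(II) Apply (I) to $\mathcal Z$ and to $\mathcal Z/(2\kappa)$.

(III) If $y$ satisfies (2), then Theorem 1(II) gives $\kappa^2\tau^2-\|u\|^2\in\mathcal M_\ell$. Apply Lemma 2(v). ∎

## 5 Optimality of the exponent

Let $\mathcal Z_\Sigma=\{\Delta\in\mathbb R^{m\times m}:\|\Delta\|_\Sigma\le1\}$, which has a representation of order $2m+1$. Consider

$$
\|(I_m\otimes\operatorname{vec}(\Delta)^T)\,y\|\le1,\qquad\forall\Delta\in\mathcal Z_\Sigma,\tag{7}
$$

with $y\in\mathbb R^{m^3}$. This constraint is of the form (1). Its feasible set is the unit ball of the norm

$$
\|y\|_\sigma=\max\{\langle y,a_1\otimes a_2\otimes a_3\rangle:\ \|a_i\|=1\}.
$$

**Theorem 3.** *For every $\varepsilon>0$ there is $c_\varepsilon>0$ such that the following holds. Let $\mathcal Y'$ be an inner approximation of (7) that is tight within $\vartheta$ and is represented, with any number of additional variables, by a linear matrix inequality of order $N$. Then*

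$$
\vartheta\ge c_\varepsilon N^{-\varepsilon}m^{1/4}.
$$

*Proof.* Assume $\varepsilon\le1$. By Lemma 1, we may assume that $\mathcal Y'=y(\mathcal S')$ is a standard representation with matrix $S'$. By Lemma 2(i), its polar is

$$
\mathcal K=\{w:\ 1-\langle w,y(\cdot)\rangle=\operatorname{tr}(FS'(\cdot))\text{ for some }F\succeq0\}.
$$

Since $\mathcal Y'$ has interior points, $\mathcal K$ is compact and $w$ is an affine function of $F$. So $\mathcal K$ also has a standard representation $w(\mathcal S)$ of order $N$.

The inclusions $\mathcal Y(\vartheta\mathcal Z_\Sigma)\subseteq\mathcal Y'\subseteq\mathcal Y(\mathcal Z_\Sigma)$ have two consequences. The set $\mathcal K$ contains every unit tensor $a_1\otimes a_2\otimes a_3$, and $\langle y,w\rangle\le\vartheta\|y\|_\sigma$ for all $y$ and all $w\in\mathcal K$.

Let $a_1,a_2,a_3$ be independent uniform unit vectors. Choose measurably $\xi\in\mathcal S$ with $w(\xi)=a_1\otimes a_2\otimes a_3$, and let $L$ be expectation over this $\xi$. Then $L$ lies in every $\mathcal L_\ell$, and $\Omega_1=m^{-3}I$. For an independent copy $a_1'$ of $a_1$,

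$$
\|\Omega_k\|^2=\big(\mathbb E\langle a_1,a_1'\rangle^{2k}\big)^3\le(2k/m)^{3k}.
$$

So Proposition 2 applies with $Q=(4j/m)^{3/2}$.

The Sudakov–Fernique inequality gives the standard bound $\mathbb E\|g\|_\sigma\le3\sqrt m$. Put $x(z)=z/(36\vartheta\sqrt m)$ if $\|z\|_\sigma\le36\sqrt m$, and $x(z)=0$ otherwise. The second case has probability at most $1/12$. Since $\mathbb E\|g\|^4\le3m^6$, it contributes at most $m^3/2$ to $\mathbb E\|g\|^2$. Also $\chi\le m/\vartheta$. Proposition 2 gives

$$
\frac1{72\vartheta\sqrt m}\le C\Big(N^\varepsilon m^{-3/4}+\frac{N^{-2\varepsilon}}{\vartheta\sqrt m}\Big).
$$

If $N$ exceeds a constant depending on $\varepsilon$, the last term is at most half the left-hand side, and the claim follows. Otherwise $m^3\le N^2$ is bounded, and $\vartheta\ge1$ suffices. ∎

Thus polynomial size forces $\vartheta\ge m^{1/4-o(1)}$, while Theorem 2 attains $O_\varepsilon(m^{1/4+\varepsilon})$. The lower bound concerns semidefinite formulations, not arbitrary algorithms.

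## 6 Application to norm approximation

The robust norm approximation problem, treated numerically in [15], is

$$
t^*=\min_y\max_{\Delta\in\mathcal Z}\|(\bar A+\Delta)y-b\|,\qquad\bar A\in\mathbb R^{m\times n}.
$$

Take $u=(\bar A+\Delta)y-b$ and $\tau=t$ in (5), and let $t_\ell$ be the infimum of $t$ over the feasible pairs $(y,t)$. Theorem 2(I) and (III) give

$$
t^*\le t_\ell\le C_\varepsilon N^\varepsilon m^{1/4}\,t^*.
$$

Moreover, every feasible pair $(y,t)$ has worst-case residual at most $t$.

**Example 1.** Let $\mathcal Z$ be a nonempty compact set defined by any combination of entrywise bounds, budget constraints, spectral and nuclear norm bounds, and semidefinite intervals $\Delta^l\preceq\Delta\preceq\Delta^u$. Suppose that $n$ and the number of these constraints are polynomial in $m$. Then so is $N$. For every fixed $\varepsilon>0$, one semidefinite program of polynomial size yields a solution whose worst-case residual is within $O(m^{1/4+\varepsilon})$ of the robust optimum.

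## Appendix A. Proofs

### A.1 Proof of Lemma 1

Restrict $\xi$ to the affine hull of the solution set, and compress $S$ to its range at a relative interior point. This makes the inequality strictly feasible.

If the solution set is unbounded, it has a recession direction $d\ne0$. The linear part $S_d$ of $S$ in this direction is positive semidefinite, and the image of $d$ is zero because the image set is bounded.

If $S_d=0$, discard this direction. Otherwise let $S'$ be the compression of $S$ to $\ker S_d$. Then $S(\xi)\succeq0$ implies $S'(\xi)\succeq0$, and $S'(\xi)\succ0$ implies $S(\xi+td)\succ0$ for large $t$. So the closure of the image does not change.

Each step reduces the order or the number of variables. We end with a bounded, strictly feasible set, and restore the order $N$ by adding an identity block. ∎

### A.2 Proof of Lemma 2

(i) Conic duality gives the form $\operatorname{tr}(FS)+c$ with $F\succeq0$ and $c\ge0$. By (3), $c=(c/N)\operatorname{tr}S$.

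(ii) This is immediate from the definition.

(iii) If $R=0$, then $a\equiv0$. Otherwise use (i), (ii) and

$$
2R(R^2-a^2)=(R-a)(R+a)^2+(R+a)(R-a)^2.
$$

(iv) The cone is a linear image of a cone of positive semidefinite Gram matrices. No nonzero Gram matrix maps to zero, because $S\succ0$ on an open set. Such an image is closed.

(v) If $\beta=0$, then $w\equiv0$. Otherwise the matrix equals

$$
\beta^{-1}[\,w\ \ \beta I\,]^T[\,w\ \ \beta I\,]+\beta^{-1}(\alpha\beta-\|w\|^2)\,e_1e_1^T.\qquad∎
$$

### A.3 A multiplicativity lemma

For $P\succeq0$ on a product $H_1\otimes\dots\otimes H_d$ of finite-dimensional complex Hilbert spaces, define

$$
\nu(P)=\max\{\operatorname{tr}[P(X_1\otimes\dots\otimes X_d)]:\ X_i\succeq0,\ \|X_i\|\le1\}.
$$

In $P^{\otimes M}$, the $M$ copies of $H_i$ are grouped into one factor. The case of rank-one $P$ in the next lemma follows from [8, Theorem 1]. We adapt the method of that paper to general $P$.

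**Lemma 3.** $\nu(P\otimes P)\le\nu(P)^2$.

*Proof.* For $A\succeq0$ and a square matrix $X=V|X|$ with $V$ unitary, apply Cauchy–Schwarz to $A^{1/2}|X|^{1/2}$ and $A^{1/2}V|X|^{1/2}$. This gives

$$
|\operatorname{tr}AX|^2\le\operatorname{tr}(A|X|)\operatorname{tr}(A|X^*|).\tag{8}
$$

If $A\succ0$, equality forces $X$ to be a scalar multiple of $|X|$. By (8), $\nu(P)$ is also the maximum of $|\operatorname{tr}[P\bigotimes_iX_i]|$ over all $X_i$ of unit norm.

Fix $M\ge2$. An operator $X$ on $H_i^{\otimes M}$ is an array with indices $a_1,a_1',\dots,a_M,a_M'$. We view it as a square matrix $X^{[s]}$ in several ways, which we call *splittings*.

- The usual splitting has row index $(a_1,\dots,a_M)$ and column index $(a_1',\dots,a_M')$.
- For $k\ne l$, the splitting $kl$ has row index $(a_k,a_k',(a_e)_{e\ne k,l})$ and column index $(a_l',a_l,(a_e')_{e\ne k,l})$.

Let $\Phi(X_1,\dots,X_d)=\operatorname{tr}[P^{\otimes M}\bigotimes_iX_i]$. In every splitting, $\Phi=\operatorname{tr}[P_s\bigotimes_iX_i^{[s]}]$ with $P_s\succeq0$. Indeed, for the splitting $kl$,

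$$
P_s=\operatorname{vec}(P)\operatorname{vec}(P)^*\otimes P^{\otimes(M-2)}.
$$

Let $\Gamma_i=\sum_YY^{\otimes M}$, where $Y$ runs over a finite family of positive definite matrices spanning $\operatorname{End}(H_i)$. By the same formula, $X\mapsto\operatorname{tr}(\Gamma_iX)$ is represented by a positive definite matrix in every splitting. Hence so is

$$
\Phi_\delta=\Phi+\delta\prod_i\operatorname{tr}(\Gamma_iX_i),\qquad\delta>0.
$$

Let $X_1,\dots,X_d$ maximize $|\Phi_\delta|$ over arrays of unit norm. Apply (8) to $\bigotimes_iX_i^{[s]}$. Both traces on the right are values of $\Phi_\delta$ at unit arrays, so equality holds. Thus every $X_i^{[s]}$ is a scalar multiple of a positive semidefinite matrix.

Choose the phase of $X_i$ so that $\operatorname{tr}(\Gamma_iX_i)>0$. Then all the $X_i^{[s]}$ are positive semidefinite, and in particular Hermitian. Composing the Hermitian symmetries of the usual splitting and the splitting $kl$ exchanges copies $k$ and $l$. So $X_i$ lies in the symmetric subspace of $\operatorname{End}(H_i)^{\otimes M}$.

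That subspace has dimension $n_i\le(M+1)^{(\dim H_i)^2}$. Its elements satisfy

$$
X_i=n_i\int\langle Z^{\otimes M},X_i\rangle\,Z^{\otimes M}\,dZ,
$$

where $Z$ is uniform on the unit sphere of $\operatorname{End}(H_i)$. Hence $|\Phi(X_1,\dots,X_d)|\le\nu(P)^M\prod_in_i$.

Letting $\delta\to0$ gives $\nu(P^{\otimes M})\le\nu(P)^M\prod_in_i$. Since $\nu(P\otimes P)^M\le\nu(P^{\otimes2M})$ and $\prod_in_i$ is polynomial in $M$, letting $M\to\infty$ proves the lemma. ∎

### A.4 Proof of Proposition 1

The idea is to choose a nearly optimal test matrix for the moments whose spectrum is as spread out as possible. If $W$ were small, repeated use of Cauchy–Schwarz would turn it into a test tensor that is better than optimal.

We have

$$
\|\Omega_k\|\le\operatorname{tr}\Omega_k\le(\sqrt r\,W)^k.\tag{9}
$$

So we may assume that $r$ exceeds any given constant depending on $\varepsilon$ and $k_0$. We may also assume that $\|\Omega_k\|>W^k$ for some $k\le k_0$, since otherwise there is nothing to prove.

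**Step 1: choice of scales.** For $0\le s\le2$, define

$$
\mu_k(s)=\max\{\operatorname{tr}(\Omega_kX):\ X\succeq0,\ \|X\|\le1,\ \|X\|_{\rm op}\le r^{-ks/2}\},
$$

and put $q_K(s)=\max_{1\le k\le K}\mu_k(s)^{1/k}$. Then

$$
\mu_k(0)=\|\Omega_k\|,\qquad r^{-k}\mu_k(0)\le\mu_k(s)\le\mu_k(0),\qquad\mu_k(2)\le r^{-k}\operatorname{tr}\Omega_k\le r^{-k/2}\mu_k(0).
$$

With (9), this gives $W/r\le q_K(s)\le\sqrt r\,W$ for $k_0\le K\le K_*$.

Let $h\ge\max\{2,5/\varepsilon\}$ be a power of two, and put $\eta_i=(12h)^{i-2h-1}$ for $0\le i\le2h$. Define $K_0=k_0$ and $K_{e+1}=hK_e2^{K_e}$, and take $K_*=K_{5h/\eta_0+1}$.

The sum $\sum_{i=0}^{2h}\log_rq_{K_e}(i/h)$ is nondecreasing in $e$, term by term, and varies by at most $5h$. So there are consecutive values $K=K_e$ and $K'=K_{e+1}\le K_*$ with

$$
q_{K'}(i/h)\le r^{\eta_0}q_K(i/h)\qquad(0\le i\le2h).
$$

Let $i$ be the largest index with $q_K(i/h)\ge r^{-\eta_i}q_K(0)$. The index $0$ qualifies and the index $2h$ does not. Put $s=i/h$ and $\eta=\eta_i$, so that $\eta_0\le\eta\le(12h)^{-2}$.

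Rescale $w$, and $W$ with it, so that $q_K(0)=r^{-\eta}$. For $1\le M\le K'$ we then have

$$
\|\Omega_M\|\le1,\qquad\mu_M(s+1/h)\le r^{-12h\eta M}.\tag{10}
$$

Also $\mu:=\mu_k(s)\ge r^{-2\eta k}$ for some $k\le K$.

It is enough to prove $W\ge r^{-5/h}$, because then $\|\Omega_M\|\le1\le(r^\varepsilon W)^M$ for $M\le k_0$. Suppose instead that $W<r^{-5/h}$.

**Step 2: the initial tensor.** Take a maximizer $X$ for $\mu_k(s)$ that is diagonal in an eigenbasis of $\Omega_k$. Write $\omega_a$ and $x_a$ for the corresponding eigenvalues. Set $x_a$ to zero whenever $\omega_a<\mu x_a/2$. This reduces $\operatorname{tr}(\Omega_kX)$ by at most $\frac\mu2\sum_ax_a^2\le\frac\mu2$. The resulting $X$ satisfies

$$
\|X\|\le1,\qquad\operatorname{tr}(\Omega_kX)\ge\mu/2,\qquad X^2\preceq\frac2\mu\,r^{-ks/2}\,\Omega_k.\tag{11}
$$

We use the following terms. A *leg* of a real tensor $U$ is an index with $r$ values. If $U$ has $2c$ legs, put $L(U)=L(\langle U,w^{\otimes2c}\rangle)$. By (10),

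$$
|L(U)|\le\|U\|\qquad\text{for }c\le K'.\tag{12}
$$

Some legs of $U$ will be arranged in *groups*, and the others are *passive*. The *marginal* of $U$ on a set of legs is the partial trace of $UU^T$ over the other legs. Let $\nu(U)$ be $\nu$ of the marginal on all grouped legs, with one tensor factor per group.

Put $d=hk$ and $U_0=X^{\otimes h}$. Each of its $d$ row legs forms a group, and its $d$ column legs are passive. As $h$ is a power of two, repeated Cauchy–Schwarz gives

$$
L(U_0)\ge(\mu/2)^h\ge v_0:=2^{-h}r^{-2\eta d}.
$$

The marginal on the grouped legs is $(X^2)^{\otimes h}$. Hypothesis (4) extends to Hermitian $X_i\succeq0$ by taking real parts. So (4) and (11) give

$$
\nu(U_0)\le\nu_0:=2^hr^{d(2\eta-s/2-5/h)}.
$$

**Step 3: doubling.** For $t=0,\dots,k$, with $M=2^t$, we construct a tensor $U_t$ with $d-t$ groups of $M$ legs each and $dM$ passive legs, such that

$$
\|U_t\|\le1,\qquad\nu(U_t)\le(r^{3t/2}\nu_0)^M,\qquad L(U_t)\ge(r^{3h\eta t}v_0)^M.\tag{13}
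$$

Each of these tensors has an even number of legs, at most $2K'$, so (12) applies.

Suppose that $U=U_t$ is given and $t<k$. Let $\Pi_a$ be the spectral projector of the marginal on group $a$ for the eigenvalues above $r^{-M(s+1/h)}$. Its rank is at most $r^{M(s+1/h)}$. Write

$$
U=\Big(\prod_a\Pi_a\Big)U+\sum_aV_a,\qquad V_a=(I-\Pi_a)\Big(\prod_{e<a}\Pi_e\Big)U.
$$

By the definition of $\nu$,

$$
\Big\|\Big(\prod_a\Pi_a\Big)U\Big\|^2\le\nu(U)\,r^{Md(s+1/h)/2}\le\big(2^hr^{k(2\eta h-3)}\big)^M\le(2^hr^{-2k})^M.
$$

On the other hand, $L(U)\ge v_0^M\ge(2^{-h}r^{-k/2})^M$. For large $r$, (12) shows that the first term of the decomposition contributes at most $L(U)/2$. Hence some $V=V_a$ has

$$
L(V)\ge L(U)/(2d).
$$

Applying projectors within groups increases neither $\|\cdot\|$ nor $\nu$. So $\|V\|\le1$ and $\nu(V)\le\nu(U)$.

View $V$ as a matrix whose row index is group $a$, and put $\sigma=VV^T$. Projectors on the other groups can only decrease the marginal on group $a$. Therefore $\operatorname{tr}\sigma\le1$ and $\sigma\preceq r^{-M(s+1/h)}I$. This says that $\sigma^{1/2}$ is feasible in the definition of $\mu_M(s+1/h)$.

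Define

$$
D=\sigma^{1/2}+r^{-M}I,\qquad U_{t+1}=V^TD^{-1}V.
$$

Each remaining group of $U_{t+1}$ consists of both copies of the corresponding group of $V$. We check the three conditions in (13).

*Norm.* We have $\|U_{t+1}\|=\|D^{-1/2}\sigma D^{-1/2}\|\le\|\sigma^{1/2}\|\le1$.

*The quantity $\nu$.* The tensor $U_{t+1}$ is the contraction of $V\otimes V$ with $\operatorname{vec}(D^{-1})$ on the doubled group $a$. The positive semidefinite operator $\operatorname{vec}(D^{-1})\operatorname{vec}(D^{-1})^T$ has Frobenius norm $\|D^{-1}\|^2\le r^{3M}$. Lemma 3 gives

$$
\nu(U_{t+1})\le r^{3M}\nu(V\otimes V)\le r^{3M}\nu(U)^2,
$$

as required.

*Value.* By (10),

$$
\operatorname{tr}(\Omega_MD)\le r^{-12h\eta M}+r^{-M/2}\le2r^{-12h\eta M}.
$$

Let $z$ be the tensor power of $w$ on the legs outside group $a$. The polynomial defined by $V$ is $\langle D^{1/2}w^{\otimes M},D^{-1/2}Vz\rangle$. Cauchy–Schwarz gives $L(V)^2\le\operatorname{tr}(\Omega_MD)\,L(U_{t+1})$. Hence, for large $r$,

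$$
L(U_{t+1})\ge\frac{r^{12h\eta M}}{8d^2}L(U)^2\ge r^{6h\eta M}L(U)^2.
$$

This proves (13) for $t+1$.

At $t=k$, (12) and (13) give $1\ge r^{3h\eta k}v_0=2^{-h}r^{h\eta k}$. This is false for large $r$, and the contradiction completes the proof. ∎

### A.5 Proof of Proposition 2

For a homogeneous polynomial $f$ with values in a Euclidean space, let $\|f\|$ be the norm of its symmetric coefficient tensor. This norm is submultiplicative for matrix polynomials.

Let $H_tf(z)=\mathbb Ef(z+\sqrt t\,g)$. For bounded $f$, the Hermite expansion and Parseval's identity show that the Taylor term of degree $a$ of $H_tf$ at a point $z$ has norm at most

$$
t^{-a/2}\big(\mathbb E\|f(z+\sqrt t\,g)\|^2\big)^{1/2}.\tag{14}
$$

**Step 1: a truncated evaluation.** Put $\beta=N^{-\varepsilon}$ and $\theta=\beta/\sqrt Q$. For a smooth symmetric matrix function $G$ on $\mathbb R^r$, with homogeneous Taylor terms $G^{(a)}$ at the origin, define

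$$
\Lambda(G)=\sum_{a=0}^j\theta^aL\big(\operatorname{tr}(S\,G^{(a)}(w))\big).
$$

By (3), $\|S\|\le N$ on $\mathcal S$. Lemma 2(iii), applied to each entry, gives $L(\|S\|^2)\le N^4$.

Let $B$ be a homogeneous matrix polynomial of degree $c\le2j$. Then $L(\|B(w)\|^2)\le Q^c\|B\|^2$, so Cauchy–Schwarz gives

$$
\theta^c\,\big|L(\operatorname{tr}(S\,B(w)))\big|\le N^2\beta^c\|B\|.\tag{15}
$$

**Step 2: certificates and their decomposition.** Since $x$ is odd, $|\langle x(z),w\rangle|\le1$ on $\mathcal S$. By Lemma 2(i), there is $F(z)\succeq0$ with

$$
\operatorname{tr}(F(z)S(\xi))=\tfrac12\big(1-\langle x(z),w(\xi)\rangle\big)\qquad\text{for all }\xi.\tag{16}
$$

Choosing the solution of least norm makes $F$ measurable. Setting $\xi=0$ shows that $F\preceq I$.

We decompose $H_1F$ as in [13]. Put $T=\lceil2\log_2N\rceil$ and $\delta=1/(2T)$, and define

$$
G_0=F,\qquad P_k=H_\delta(G_k^{1/2}),\qquad G_{k+1}=H_\delta G_k-P_k^2.
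$$

The matrix $G_{k+1}$ is the variance of $G_k^{1/2}$ under Gaussian noise. If $0\preceq G_k\preceq4^{-k}I$, then

$$
0\preceq G_{k+1}\preceq H_\delta\big((G_k^{1/2}-2^{-k-1}I)^2\big)\preceq4^{-k-1}I.
$$

So these bounds hold for every $k$. Telescoping gives

$$
H_1F=\sum_{k=0}^{T-1}H_{1-(k+1)\delta}(P_k^2)+H_{1/2}G_T.\tag{17}
$$

**Step 3: approximate positivity.** Let $P$ be any translate of one of the $P_k$. By (14), $\|P^{(a)}\|\le\sqrt N\,\delta^{-a/2}$.

Let $\widehat P=\sum_{a\le j}\theta^aP^{(a)}(w)$. Then $\operatorname{tr}(S\widehat P^2)\in\mathcal M_j$, so $L$ is nonnegative on it. This value differs from $\Lambda(P^2)$ only by the terms coming from $P^{(a)}P^{(e)}$ with $a,e\le j<a+e$. By (15),

$$
\Lambda(P^2)\ge-j^2N^3\delta^{-j}\beta^j\ge-j^2(2T)^j/N.
$$

Each summand in (17) is an average of such functions $P^2$. Their derivatives are bounded, so $\Lambda$ commutes with the averaging.

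For the last term of (17), we have $\|G_T\|\le\sqrt N\,4^{-T}\le N^{-3}$. Thus (14) and (15) give $|\Lambda(H_{1/2}G_T)|\le C$. Since $T^{j+1}/N\le C$, we conclude that

$$
\Lambda(H_1F)\ge-C.\tag{18}
$$

**Step 4: evaluation.** Let $x^{(a)}$ be the Taylor terms of $H_1x$ at the origin. They vanish for even $a$, have norm at most $\chi$ by (14), and satisfy $x^{(1)}(z)=\mathbb E[\langle g,z\rangle x(g)]$. From (16),

$$
2\Lambda(H_1F)=1-\theta\,\mathbb E\langle x(g),\Omega_1g\rangle-\sum_{\substack{3\le a\le j\\a\text{ odd}}}\theta^aL\big(\langle x^{(a)}(w),w\rangle\big).
$$

Each term of the last sum has absolute value at most $\theta^a\chi\|\Omega_{(a+1)/2}\|\le\chi\beta^3\sqrt Q$. Use (18) and divide by $\theta$:

$$
\mathbb E\langle x(g),\Omega_1g\rangle\le C\beta^{-1}\sqrt Q+j\beta^2\chi Q.\qquad∎
$$

## References

[1] B. Barak, S. Hopkins, J. Kelner, P. Kothari, A. Moitra, A. Potechin. A nearly tight sum-of-squares lower bound for the planted clique problem. *SIAM J. Comput.* 48, 2019.

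[2] B. Barak, P. Kothari, D. Steurer. Quantum entanglement, sum of squares, and the log rank conjecture. *STOC*, 2017.

[3] A. Ben-Tal, L. El Ghaoui, A. Nemirovski. *Robust Optimization*. Princeton University Press, 2009.

[4] A. Ben-Tal, A. Nemirovski, C. Roos. Robust solutions of uncertain quadratic and conic-quadratic problems. *SIAM J. Optim.* 13, 2002.

[5] V. Bhattiprolu, E. Lee, A. Naor. A framework for quadratic form maximization over convex sets through nonconvex relaxations. *STOC*, 2021.

[6] A. Brieden, P. Gritzmann, R. Kannan, V. Klee, L. Lovász, M. Simonovits. Deterministic and randomized polynomial-time approximation of radii. *Mathematika* 48, 2001.

[7] S. Gharibian, C. Hecht, D. Rudolph. Semidefinite extension complexity of the separable set, with applications to approximate disentanglers. arXiv:2609.09033.

[8] N. Guo, P. Yao, H. Zhou. Exact multiplicativity under conjugate pairing: QMA(k) parallel repetition, channel norms, and entanglement. arXiv:2612.47141.

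[9] S. Hopkins, P. Kothari, A. Potechin, P. Raghavendra, T. Schramm, D. Steurer. The power of sum-of-squares for detecting hidden structures. *FOCS*, 2017.

[10] S. Hopkins, S. Tiegel. Algorithms with polynomially-improved approximation factors for the $2\to q$ norm, and applications. arXiv:2605.25303.

[11] A. Juditsky, G. Kotsalis, A. Nemirovski. Tight computationally efficient approximation of matrix norms with applications. arXiv:2110.04389.

[12] K. Kellner, T. Theobald, C. Trabandt. A semidefinite hierarchy for containment of spectrahedra. arXiv:1308.5076.

[13] P. Kothari, A. Lin. Exponential lower bounds on semidefinite programming relaxations for CSPs. arXiv:2612.02300.

[14] J. Lee, P. Raghavendra, D. Steurer. Lower bounds on the size of semidefinite programming relaxations. *STOC*, 2015.

[15] A. Marandi, A. Ben-Tal, D. den Hertog, B. Melenberg. Extending the scope of robust quadratic optimization. arXiv:1909.01762.

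[16] C. Scherer, C. Hol. Matrix sum-of-squares relaxations for robust semi-definite programs. *Math. Program.* 107, 2006.

[17] A. M.-C. So. Deterministic approximation algorithms for sphere constrained homogeneous polynomial optimization problems. *Math. Program.* 129, 2011.

[18] Exponential lower bounds for linear and semidefinite formulations and their approximations via bounded independence. arXiv:2612.35578.
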